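\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\T{\mathbb{T}}
\newcommand\HH{\mathbb{H}}
\newcommand\D{\mathbf{D}}
\newcommand\Oo{\mathcal{O}}
\newcommand\Ff{\mathcal{F}}
\newcommand\Hh{\mathcal{H}}
\newcommand\Aa{\mathcal{A}}
\newcommand\Ll{\mathcal{L}}
\newcommand\Mm{\mathcal{M}}
\newcommand\Rr{\mathcal{R}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fn{\mathfrak{n}}
\newcommand\ind{\mathrm{ind}}
\newcommand\val{\mathrm{val}}
\newcommand\ord{\mathrm{ord}}
\newcommand{\ba}{\backslash}
\newcommand\lgr{\longrightarrow}
\newtheorem{lem}{\textsc{Lemma}}[section]
\newtheorem{prop}[lem]{\textsc{Proposition}}
\newtheorem{coro}[lem]{\textsc{Corollary}}
\newtheorem{theo}[lem]{\textsc{Theorem}}
\numberwithin{equation}{section}

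\begin{document}

\title{On the functorial transfer of non--classical Hida families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Over a totally imaginary field, Hida families are built from torsion in cohomology, and their classical points need not be dense. Calegari and Mazur have conjectured that they nevertheless obey Langlands functoriality. We prove this for the transfer from $Sp(2m)$ and $SO(2m+1)$ to the general linear group, for the families containing a sufficiently regular classical point, unramified at $p$, whose transfer is cuspidal. Over a CM field this attaches Galois representations to these families. The transfer is produced by a residual Eisenstein class, restricted to the boundary face of a maximal parabolic subgroup.

\section{Introduction}

Let $F$ be a totally imaginary number field of degree $2d$, with ad\`eles $\A$. Let $G$ be the split group $Sp(2m)$ or $SO(2m+1)$ over $F$, and set $n=2m+1$ or $n=2m$ accordingly, so that the dual group of $G$ lies in $GL(n)$. We consider the quotients
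$$
S_K=G(F)\ba G(\A)/K_\infty K .
$$
Their complex cohomology is described by automorphic forms, which transfer to $GL(n)$ by the work of Arthur \cite{Ar}. This paper concerns the part of their $p$--adic cohomology that automorphic forms do not describe.

Fix a prime $p$ and identify $\bar\Q_p$ with $\C$. Let $\Oo$ be the ring of integers of a finite extension of $\Q_p$ containing the conjugates of $F$ and the square roots of all integers. An index $0$ will denote the points of a group in $\Oo_F\otimes\Z_p$. Let $B=TN_B$ be the standard Borel subgroup of $G$. Fix a neat tame level $K^p$, equal to $G(\Oo_{F_v})$ outside a finite set $\Sigma$ of places prime to $p$. Hida's module, in the lowest cuspidal degree $b=d\dim N_B$, is
\begin{equation}
\D=\varprojlim_{K_p\supset N_{B,0}}H_b(S_{K^pK_p},\Oo)^{\ord}.
\end{equation}
It is finite over $\Lambda=\Oo[[T_0]]$. Let $\T\subset\mathrm{End}(\D)$ be the $\Lambda$--algebra generated by the unramified Hecke algebra $\Hh$ outside $\Sigma$ and $p$. We have in the same way $T_n$, $b_n$, $\D_n$, $\Lambda_n$, $\Hh_n$, $\T_n$ for $GL(n)$, with the same set $\Sigma$. The homomorphism
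$$
\nu:T_n\lgr T,\qquad \nu(x)_i=x_i/x_{n+1-i}\quad(1\le i\le m)
$$
defines a surjection $\Lambda_n\to\Lambda$. By the Satake isomorphism it also defines the usual transfer $\Hh_n\to\Hh$, $h\mapsto h^G$, which is surjective.

Calegari and Mazur \cite[\S1.1]{CM} have conjectured that the points of such Hecke algebras are subject to Langlands functoriality. Here this predicts a homomorphism $\T_n\to\T$. The established way to construct a $p$--adic transfer, due to Chenevier \cite{Ch} and put in a general form by Hansen \cite{Han}, is to interpolate the classical transfer. It requires a Zariski--dense set of classical points. Calegari and Mazur exhibit a Hida family over an imaginary quadratic field with only finitely many, and conjecture that this is typical. Our main result requires one classical point.

\begin{theo}
Let $\pi$ be a cuspidal representation of $G(\A)$ and $\Pi$ its transfer to $GL(n,\A)$, both with non--zero vectors of the chosen tame levels. Assume that:

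$(a)$ $\Pi$ is cuspidal;

$(b)$ $\pi_\infty$ has infinitesimal character $\lambda+\rho$, where $\lambda$ is an algebraic weight and $\lambda-2\rho$ is dominant;

$(c)$ $\pi$ and $\Pi$ are unramified above $p$, and $\pi$ is ordinary.

\noindent Denote by a hat the completion, over $\bar\Q_p$, at the points defined by $\pi$ and $\Pi$. Then there is an isomorphism of $\hat\Lambda$--algebras
$$
\hat\T_n\otimes_{\hat\Lambda_n}\hat\Lambda\ \xrightarrow{\ \sim\ }\ \hat\T
$$
sending $h$ to $h^G$ for all $h\in\Hh_n$. The module $\hat\D$ is free over $\hat\T$, and every irreducible component of $\mathrm{Spec}\,\hat\T$ has dimension at least $md$.
\end{theo}

Let $\T_\pi$ be the image of $\T$ in $\hat\T$. Its spectrum is the union of the irreducible components of $\mathrm{Spec}\,\T$ containing $\pi$.

\begin{coro}
$(i)$ There is a surjection $\T_n\to\T_\pi$ compatible with $\Lambda_n\to\Lambda$ and $\Hh_n\to\Hh$. It identifies $\mathrm{Spec}\,\T_\pi$ with the union of the components of $\mathrm{Spec}(\T_n\otimes_{\Lambda_n}\Lambda)$ containing $\Pi$.

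$(ii)$ If $F$ is a CM field, there is a continuous $n$--dimensional determinant of $\mathrm{Gal}(\bar F/F)$, with values in the reduced quotient of $\T_\pi$, whose Frobenius polynomials are the standard Hecke polynomials at almost all places. In particular every $\bar\Q_p$--point of $\T_\pi$ has a Galois representation.
\end{coro}

Part $(i)$ is both a transfer and a descent. For $G=SL(2)$ it is the symmetric square lift of the Hida families through a non--dihedral form of weights $\ge4$ and level prime to $p$. The groups in $(ii)$ have no Shimura varieties. When $F$ is not CM, the cuspidal classical points of any of these families lie in an analytic subspace of smaller dimension (\S5.3). We do not prove the conjecture in full: components containing no point as in the theorem are not reached.

The starting point is the method of Scholze \cite{Sc}, extended by Clozel \cite{Cl2} to all maximal parabolic subgroups $P=MN$. It carries torsion classes from $M$ to the ambient group through the boundary. We apply it to
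$$
M=GL(n)\times G\subset G',
$$
in order to compare the two factors of $M$ with each other. Because $\Pi$ is the transfer of $\pi$, the Eisenstein series induced from $\Pi\otimes\pi$ has a pole. Its residue is cohomological, and restricts on the boundary to the product of the classes of $\Pi$ and $\pi$. The obstructions to deforming any of these three classes lie one degree higher. In that degree the residual cohomology embeds \textit{diagonally} in the cohomology of the boundary. The three classes therefore deform together.

The other ingredients have precedents. The non--vanishing of residual classes in their lowest degree is due to Rohlfs and Speh \cite{RS}, and the residues in question are among those studied by M{\oe}glin \cite{Mo}. The passage to the next degree by deforming the Archimedean representation is that of Prasanna and Venkatesh \cite{PV}. Ordinary boundary cohomology appears in Harder \cite{Ha} and in \cite[\S5]{ACC}, \cite{CN}. Lemma 2.2 is close to results of Hansen and Thorne \cite{HT}. We use Arthur's classification; for the results left pending in \cite{Ar}, see \cite{AG} and \cite{HD}.

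In \S2 we recall what is needed from Hida theory. In \S3 we study the residual representation. In \S4 we construct the restriction to the boundary with torsion coefficients and determine its effect on Hecke operators. The proofs are completed in \S5, which ends with the limits of the method.

\section{Ordinary cohomology near a classical weight}

\subsection{} A weight of a split torus is a family $(\kappa_\tau)$ of algebraic characters, indexed by the embeddings $\tau:F\to\C$. It defines a character of the points over $F_\infty$ and over $F_p=F\otimes\Q_p$. A single character, or half--sum of roots, is viewed as a constant family. Induction and Jacquet modules are normalised.

For a linear group $R$ over $F$ we write $S^R_K=R(F)\ba R(\A)/K_\infty K$. (Dividing by the split centre would not change the homotopy type.) If $C\subset R(F_p)$ is compact and $Y$ is a finite discrete $C$--module, $H^\bullet(S^R_{K^pC},Y)$ is the direct limit over the compact open subgroups containing $C$.

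Let $R$ be split reductive, $Q=LN_Q$ a parabolic subgroup, and $\rho_Q$ the half--sum of the roots of $N_Q$. Let $V$ be an irreducible algebraic representation whose quotient $V_{N_Q}$ is a character $\chi$ of $L$. Fix a central cocharacter $\mu$ of $L$, positive on the roots of $N_Q$, and put $t=\mu(p)$. For a finite $L_0$--module $Y$ of $p$--power order, with $t$ acting trivially, the operator $U_t=[Q_0tQ_0]$ acts on $H^\bullet(S^R_{K^pQ_0},Y)$. The ordinary part, on which it is invertible, is a finite direct summand.

Let $X$ be a continuous, finite--dimensional, \textit{unipotent} $\bar\Q_p$--representation of $(L^{\rm ab})_0$, with a stable lattice $X^\circ$ over a finite extension of $\Oo$. We set
$$
\HH^i_R(X)=\varinjlim_{K^p}\Big(\varprojlim_k H^i\big(S^R_{K^pQ_0},\chi\otimes X^\circ/p^k\big)^{\ord}\otimes\bar\Q_p\Big).
$$
These are admissible representations of $R(\A_f^p)$, and a short exact sequence in $X$ gives a long exact sequence. We use the standard facts of Hida theory: see \cite{Hi}, \cite[\S6]{KT}, and \cite{TU}, \cite[\S2.2]{CN} for parabolic subgroups. The ordinary part does not depend on the depth of the level, and $\chi(t)^{-1}t$ is topologically nilpotent on the kernel of $V\to\chi$. Hence this map induces an isomorphism
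\begin{equation}
\Big(\varinjlim_K H^i(S_K^R,V)\Big)^{Q_0,\ord}=\HH^i_R(\C),
\end{equation}
the operator on the left being $\chi(t)^{-1}U_t$. For an admissible representation $\sigma$ of $R(F_p)$, the space $\sigma^{Q_0,\ord}$ is identified with the $L_0$--invariants in the part of the Jacquet module $\sigma_Q$ where the eigenvalues of $t$ have valuation
\begin{equation}
\val\,(\chi-\rho_Q)(t).
\end{equation}

Assume that $Q$ is a Borel subgroup, and let $\D^{(j)}$ be defined as in (1.1), in degree $j$. These are the homology modules of a perfect complex which computes the ordinary cohomology with any coefficients $Y$. There is therefore a Hecke--equivariant spectral sequence
\begin{equation}
\mathrm{Ext}^i_\Lambda(\D^{(j)},\chi\otimes X)\ \Longrightarrow\ \HH_R^{i+j}(X)^{K^p}.
\end{equation}
The completion $\hat\Lambda$ of $\Lambda\otimes\bar\Q_p$ at $\chi$ is a power series ring. By $X\mapsto\chi\otimes X$ we identify unipotent representations with $\hat\Lambda$--modules of finite length.

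\subsection{} By a \textit{cohomological functor} we will mean a pair $\Ff=(\Ff^0,\Ff^1)$ of $\hat\Lambda$--linear functors of $X$, with finite--dimensional values, and with natural exact sequences
$$
0\to\Ff^0(X')\to\Ff^0(X)\to\Ff^0(X'')\to\Ff^1(X')\to\Ff^1(X)\to\Ff^1(X'').
$$
Morphisms commute with the connecting maps, up to a fixed sign. If $h$ is an endomorphism of $\Ff$, the part on which $h$ is invertible is a direct summand, and is again a cohomological functor.

\begin{lem}
If a morphism $\Ff_1\to\Ff_2$ is bijective on $\Ff_1^0(\C)$ and injective on $\Ff_1^1(\C)$, then $\Ff_1^0(X)\to\Ff_2^0(X)$ is bijective for all $X$.
\end{lem}

This follows by induction on the length of $X$, applying the five lemma to a sequence $0\to\C\to X\to X''\to0$.

\subsection{} We use the following results of Arthur.

\vskip2mm

(A1) A discrete automorphic representation $\sigma$ of a split symplectic or odd orthogonal group has a parameter $\psi=\boxplus\,\tau_i[k_i]$, which gives its Satake parameters. Here the $\tau_i$ are unitary cuspidal, and $\tau[k]=\tau|\det|^{(k-1)/2}\boxplus\dots\boxplus\tau|\det|^{(1-k)/2}$. Each $\sigma_v$ belongs to the packet of $\psi_v$ \cite[Theorem 1.5.2]{Ar}.

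(A2) If $\psi_v$ factors through a Levi subgroup, its packet consists of constituents of the representations induced from the packet of this subgroup \cite[\S1.5, Proposition 2.4.3]{Ar}.

\vskip2mm

By Jacquet and Shalika \cite{JS}, the cuspidal terms of an isobaric sum are determined by almost all its Satake parameters. The exponents of the unramified components of $\Pi$ are at most $\frac12-\frac1{n^2+1}$ in absolute value \cite{LRS}.

Put $a=\lambda+\rho$. If $v$ is Archimedean, or if $\Pi_v$ is unramified, then $\Pi_v=\ind(\eta_v\circ\nu)$ for a character $\eta_v$ of $T(F_v)$. At an Archimedean place $v=\{\tau,\bar\tau\}$, purity \cite[Lemme 4.9]{Cl1} gives $a_\tau=a_{\bar\tau}$, and we take $\eta_v=(z/\bar z)^{a_\tau}$. Above $p$, the ordinarity of $\pi$ means that we can take
\begin{equation}
\val\,\eta_p(x)=-\val\,a(x)\qquad(x\in T(F_p)).
\end{equation}
In both cases $\ind_B^G\eta_v$ is irreducible. (Above $p$, (2.4) and $(b)$ show that $\eta_v$ is regular and that $\eta_v\circ\alpha^\vee\ne|\ |^{\pm1}$.) Its ordinary part at $p$ is a line, as is that of $\Pi_p$.

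An index $\psi$ will denote the generalised eigenspace, for the Hecke operators at almost all places, defined by a parameter $\psi$. By (A1) and \cite{JS}, the space $\Aa_\Pi$ of automorphic forms on $G$ consists of cusp forms. By (A2), all its constituents agree with $\pi$ at infinity and above $p$. For $GL(n)$ the corresponding space is $\Pi\otimes\C[\log|\det|]$.

By Franke's theorem \cite{F}, these spaces compute (2.1). The Archimedean calculation is as follows. With the notation of \S2.1, assume that $V$ is self--dual and that $\chi_\tau=\chi_{\bar\tau}$. Let $\theta$ be the unitary character $\prod_v(z/\bar z)^{\rho_Q-\chi_\tau}$ of $L(F_\infty)$. If $Z$ has the generalised infinitesimal character of the trivial representation of $L(F_\infty)$, then, functorially in $Z$,
\begin{equation}
H^{d\dim N_Q+j}\big(\mathfrak r,K_\infty;\ind_Q^R(\theta\otimes Z)\otimes V\big)=H^j(\mathfrak l,K_{L,\infty};Z).
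\end{equation}
This follows from Shapiro's lemma and Kostant's theorem \cite[III.3]{BW}. At each place, the only constituent of the $\fn_Q$--cohomology which contributes is $H^{\rm top}(\fn_Q,V_\tau)\otimes H^0(\fn_Q,V_{\bar\tau})$.

For $G$ and $GL(n)$ we take the Borel subgroups, and the highest weights $\lambda$ and $\lambda\circ\nu$. Let $\Ff_G^j(X)$ and $\Ff_n^j(X)$ be the subspaces of $\HH_G^{b+j}(X)_\Pi$ and $\HH_{GL(n)}^{b_n+j}(X)_\Pi$ of the vectors unramified outside $\Sigma$. Put
$$
\fa^*=\mathrm{Hom}_{\rm cont}(T(F_\infty),\C),
$$
a space of dimension $md$, and define $\fa_n^*$ likewise. Then (2.5) gives
\begin{equation}
\Ff_G^j(\C)=\bigoplus_\sigma m(\sigma)\otimes\sigma\otimes\wedge^j\fa^*,\qquad
\Ff_n^j(\C)=\Pi_\Sigma\otimes\wedge^j\big(\fa_n^*/\C\log|\det|\big).
\end{equation}
Here $\sigma$ runs over the irreducible representations of $G(F_\Sigma)$ which occur, and $m(\sigma)$ is a multiplicity space. In particular these functors vanish for $j<0$, and at each level $K$ in $\Sigma$ they are cohomological functors. By (2.3) and Nakayama's lemma, $\Ff_G^0(X)^K=\mathrm{Hom}_{\hat\Lambda}(\hat\D,X)$ for $K$ neat, and similarly for $GL(n)$.

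We now remove the levels. Only finitely many $\sigma$ have vectors of a given level. By the density theorem, any family of linear maps $\sigma^K\to\sigma^{K'}$ is induced by one Hecke operator at $\Sigma$. For each $\sigma$, choose at some level an operator which is a projector of rank one in $\sigma$ and is zero in the other representations. It cuts out a cohomological functor $\Ff_\sigma$, with
$$
\Ff_\sigma^j(\C)=m(\sigma)\otimes\wedge^j\fa^*.
$$
Any linear form on $\sigma^K$, extended by zero on the other representations, is then induced by a morphism $\Ff_G^K\to\Ff_\sigma$ commuting with $\Hh$. Taking bases of linear forms, we obtain from Lemma 2.1
\begin{equation}
(\Ff_G^0)^K\cong\bigoplus_\sigma(\Ff_\sigma^0)^{\dim\sigma^K}.
\end{equation}

The same construction for $GL(n)$, over $\hat\Lambda_n$, gives one functor $\Ff_\Pi$. Since $\Ff^0_\Pi(\C)$ is a line, $\Ff_\Pi^0$ is represented by a cyclic module, on which $\Hh_n$ must act by scalars. Hence:

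\begin{lem}
$\hat\T_n$ is a quotient of $\hat\Lambda_n$, independent of the level in $\Sigma$, and $\Ff_\Pi^0(X)=\mathrm{Hom}_{\hat\Lambda_n}(\hat\T_n,X)$.
\end{lem}

\section{The residual representation}

\subsection{} Let $G'$ be the split group of the same type as $G$ and of rank $n+m$. Let $P=MN$ be its standard parabolic subgroup with $M=GL(n)\times G$, and $B_M$ the standard Borel subgroup of $M$. On $T'=T_n\times T$ we use the coordinates $(x_1,\dots,x_n;y_1,\dots,y_m)$, and $\det$ is the determinant of $GL(n)$. We extend $\nu$ to $T'$ by the identity on $T$:
$$
\nu(x;y)_i=x_i\,y_i\,x_{n+1-i}^{-1}.
$$

Choose integers $\mu_1>\dots>\mu_m>0$. From now on $Q=LN_Q$ is the parabolic subgroup of $G'$ defined by the cocharacter
$$
\mu=(\mu_1,\dots,\mu_m,(0),-\mu_m,\dots,-\mu_1;\ \mu_1,\dots,\mu_m),
$$
where the zero is present if $n$ is odd. Thus $L=GL(3)^m$, with a further factor $Sp(2)$ if $n$ is odd. The $i$--th factor $GL(3)$ has coordinates $(x_i,y_i,x_{n+1-i}^{-1})$, so $\nu$ identifies $L^{\rm ab}$ with $T$.

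We have $Q\cap M=B_M$, and $P\cap L$ is the standard Borel subgroup $B_L$ of $L$. We obtain two Borel subgroups of $G'$,
$$
B^P=B_MN,\qquad B^Q=B_LN_Q.
$$
The half--sums of the roots of $B_L$, $B_M$, $N$ and $N_Q$ are
\begin{equation}
\rho_L=\det,\qquad\rho_M=\rho\circ\nu,\qquad\rho_P=n\det,\qquad\rho_Q=3\rho\circ\nu.
\end{equation}

Let $V'$ be the representation of $G'$ whose highest weight, for $B^Q$, is $\lambda'=(\lambda-2\rho)\circ\nu$. This is dominant by $(b)$. The quotient $V'_{N_Q}$ is the character $\chi'=-\lambda'$, and $\rho_Q-\chi'=a\circ\nu$. The infinitesimal character $a\circ\nu+\rho_L$ is strictly dominant, and $a\circ\nu-\rho_L$ is conjugate to it under $W_L$. Therefore
\begin{equation}
\langle a_\tau\circ\nu\pm\rho_L,\alpha^\vee\rangle\ge1\qquad\text{for the roots $\alpha$ of $N_Q$.}
\end{equation}
We put $b'=d\dim N_Q$ and, wherever $\eta_v$ is defined,
$$
\xi_v=(\eta_v\circ\nu)\,|\det|^{-1}=(\eta_v\circ\nu)\,\delta_{B_L}^{-1/2}.
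$$

We will use the following consequence of the factorisation of intertwining operators.

\vskip2mm

(B) Let $B'$, $B''$ be Borel subgroups containing $T'$, and $\xi$ a character of $T'(F_v)$. Assume that the principal series of $SL(2)$ defined by $\xi\circ\alpha^\vee$ is irreducible for every root $\alpha$ separating $B'$ from $B''$. Then $\ind_{B'}\xi\cong\ind_{B''}\xi$, by an isomorphism which extends holomorphically to the nearby characters.

\subsection{} Consider the Eisenstein series attached to
$$
I(s)=\ind_P^{G'}(\Pi|\det|^s\otimes\Aa_\Pi).
$$
For a constituent $\pi'$ of $\Aa_\Pi$ and a large set of places $S$, the intertwining operator is
$$
\Mm(s)=\frac{L^S(s,\Pi\times\Pi)\,L^S(2s,\Pi,r)}{L^S(s+1,\Pi\times\Pi)\,L^S(2s+1,\Pi,r)}\ \bigotimes_{v\in S}\Mm_v(s),
$$
where $r$ is the exterior or the symmetric square. At $s=1$ the first $L$--function has a simple pole, and the other three are absolutely convergent products. The local operators vanish identically at no point, and the poles of $\Mm(s)$ for $\mathrm{Re}\,s>0$ are simple \cite[IV.3.11]{MW}. Hence all the $\Mm_v(s)$ are holomorphic at $s=1$, and $\Mm(s)$ has a pole there.

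The residues form a space $\Ll$ of square--integrable forms, with parameter $\Pi[3]$. The constant term identifies it with the subspace of $I(-1)$ which is the sum, over $\pi'$, of the products $\bigotimes_vJ(\pi'_v)$. Here $J(\pi'_v)$ is the image of $\Mm_v(1)$. It is non--zero and semisimple, and contains the spherical vector if the data are unramified.

\begin{lem}
No cuspidal representation of $G'(\A)$ is isomorphic to a subrepresentation of $I(-1)$.
\end{lem}

Suppose that $\sigma$ is cuspidal and embeds in $\ind(\Pi|\det|^{-1}\otimes\pi')$. Form the Eisenstein series induced from $\Pi|\det|^s\otimes\sigma$, on the group with Levi subgroup $GL(n)\times G'$. Its intertwining operator is the restriction of an operator $\Mm_3\Mm_2\Mm_1$ on $\ind(\Pi|\det|^s\otimes\Pi|\det|^{-1}\otimes\pi')$, whose factors move the two exponents as follows:
$$
(s,-1)\lgr(-1,s)\lgr(-1,-s)\lgr(-s,-1).
$$
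At $s=1$, $\Mm_1$ is a convergent product of convergent integrals. The operator $\Mm_2$ is induced from $\Mm(s)$. The operator $\Mm_3$ comes from the unitary axis of $GL(2n)$, so it is holomorphic and invertible.

The residue of $\Mm_2\Mm_1$ is thus a non--zero multiple of the product of the local operators $\Mm_{2,v}\Mm_{1,v}$. These do not vanish on $\ind(\Pi_v|\det|\otimes\sigma_v)$. Indeed, they are integrals over a closed subgroup of the unipotent radical opposite to the parabolic subgroup from which we induce. Take a section supported in the open cell, of the form $\phi\otimes u$ with $\phi$ compactly supported and $u\in\Pi_v\otimes\sigma_v$. Its integral is $(\int\phi)\,u(1)$, where $u$ is viewed as a function on $G'(F_v)$, and this can be made non--zero.

The Eisenstein series therefore has a pole at $s=1$. Since $\sigma$ is cuspidal, the residue is square--integrable. Its Satake parameters are those of $\Pi[3]\boxplus\Pi|\det|\boxplus\Pi|\det|^{-1}$. This contradicts (A1), because in a sum $\boxplus\,\tau_i[k_i]$ the term $\Pi$ occurs at least as often as $\Pi|\det|$.

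\subsection{} Consider the Archimedean places, and put $J_\infty=J(\pi_\infty)$. By Shapiro's lemma and Kostant's theorem, the cohomology of $I(-1)_\infty\otimes V'$ is, up to a shift, that of $\Pi_\infty\otimes\pi_\infty$, namely $\wedge^\bullet(\fa_n^*\oplus\fa^*)$.

\begin{lem}
$(i)$ $J_\infty=\ind_Q^{G'}(\eta_\infty\circ\nu)$, and it is irreducible. Its cohomology with coefficients in $V'$ vanishes below degree $b'$, and is $\wedge^j\fa^*$ in degree $b'+j$ for $j=0,1$.

$(ii)$ The cohomology of $I(-1)_\infty$ begins in degree $b'$. The inclusion of $J_\infty$ is an isomorphism in this degree, and in degree $b'+1$ it is, up to a non--zero scalar,
$$
\fa^*\lgr\fa_n^*\oplus\fa^*,\qquad\varphi\longmapsto(\varphi\circ\nu,\varphi).
$$

$(iii)$ The cohomology of $I(1)_\infty$ vanishes in degrees $\le b'+1$.
\end{lem}

The roots separating $B^P$ from $B^Q$ are not in $L$. For such a root, (3.2) shows that $\xi_v\circ\alpha^\vee$ is of the form $z^k\bar z^l$ with $kl<0$. The corresponding principal series of $SL(2,\C)$ is irreducible, so (B) gives
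$$
I(-1)_\infty=\ind_{B^P}\xi_\infty\cong\ind_{B^Q}\xi_\infty=\ind_Q\big((\eta_\infty\circ\nu)\otimes Z\big),
$$
where $Z$ is the space of functions on $B_L\ba L$. The constants give the submodule $\ind_Q(\eta_\infty\circ\nu)$, which is unitary. Now $I(-1)_\infty$ is dual to a standard module, so $J_\infty$ is its only irreducible submodule. The two submodules are therefore equal. Then (2.5) gives $(i)$, and $(ii)$ in degrees $\le b'$.

An element $\varphi\in\fa^*$ defines an extension $X_\varphi$ of $\C$ by $\C$, on which $L$ and $T'$ act through $\nu$. By (2.5), the class $\varphi$ of degree $b'+1$ is the image of the lowest class under the connecting map of $\ind_Q((\eta_\infty\circ\nu)\otimes X_\varphi)$. By the holomorphy in (B), the inclusion extends to a map from this module to $\ind_{B^P}(\xi_\infty\otimes X_\varphi)$. The connecting map of the latter sends the lowest class to the restriction of $\varphi\circ\nu$ to $T'=T_n\times T$. This completes $(ii)$.

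For $I(1)_\infty$ the first argument applies with $Z=\ind_{B_L}^L\delta_{B_L}^{1/2}$. The cohomology of this module begins in the degree given by the real dimension of the unipotent radical of $B_L(F_\infty)$, which is at least $6$. This proves $(iii)$.

Next consider the places above $p$. The local component of $I(-1)$ is $I_p=\ind_{B^P}\xi_p$.

\begin{lem}
The space $I_p^{Q_0,\ord}$ is a line, spanned by a function $f_p$ with $f_p(1)=1$. It is contained in every non--zero subrepresentation of $I_p$.
\end{lem}

By the geometric lemma \cite[\S2]{BZ}, the Jacquet module of $I_p$ along $Q$ is filtered by principal series of $L$ with characters $w\xi_p$, one for each coset $W_Lw$. By (2.4), $\xi_p$ has the valuation of $-(a\circ\nu-\rho_L)$. By (3.2), condition (2.2) holds for the trivial coset and for no other. So the ordinary part is a line.

The trivial coset corresponds to the $Q$--subquotient of $I_p$ formed by the functions on $B^PQ$ with compact support modulo $B^P$. In it, let $f$ be the $Q_0$--invariant function supported on $B^PQ_0$ with $f(1)=1$. Since $tQ_0t^{-1}\subset Q_0$, the function $U_tf$ is supported on the same set, so $f$ is an eigenvector. Its image in the Jacquet module is non--zero, so it is ordinary. As $U_t$ is locally finite on $I_p^{Q_0}$, $f$ is the restriction of an ordinary vector $f_p$.

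Let $\alpha$ be a root of $B^Q$ which is not a root of $B^P$. Then $-\alpha$ is a root of $N$, so $\langle\rho_L,\alpha^\vee\rangle\le-1$, and (3.2) gives $\langle a_\tau\circ\nu-\rho_L,\alpha^\vee\rangle\ge3$. Comparing valuations, we see that $\xi_v\circ\alpha^\vee$ is neither quadratic nor $|\ |^{\pm1}$. By (B), $I_p\cong\ind_Q(\ind_{B_L}^L\xi_p)$. The Jacquet module of a non--zero subrepresentation maps non--trivially to $\ind_{B_L}^L\xi_p$, whose only irreducible submodule is the character $\eta_p\circ\nu$. It therefore has an ordinary part. This proves the lemma.

\subsection{} Let $\Ff_{G'}^j(X)$ be the subspace of $\HH^{b'+j}_{G'}(X)_{\Pi[3]}$ of the vectors unramified outside $\Sigma$. It is defined by means of $Q$ and $V'$, for unipotent representations $X$ of $(L^{\rm ab})_0=T_0$.

\begin{prop}
For $i\le b'+1$, the space $\HH^i_{G'}(\C)_{\Pi[3]}$ is computed by the discrete spectrum. We have $\Ff^j_{G'}=0$ for $j<0$, and
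$$
\Ff^j_{G'}(\C)=(\Rr\oplus\mathcal C)\otimes\wedge^j\fa^*\quad(j=0,1),\qquad
\Rr=\bigoplus_\sigma m(\sigma)\otimes J(\sigma).
$$
Here $\Rr$ and $\mathcal C$ are semisimple $G'(F_\Sigma)$--modules with no common constituent.
\end{prop}

Decompose the automorphic forms with the eigenvalues of $\Pi[3]$ according to their cuspidal support \cite{FS}. By (A1) and \cite{JS}, the support is either on $G'$ or of the form $\Pi|\det|^{\pm1}\otimes\pi'$ with $\pi'\subset\Aa_\Pi$. For the forms of the second kind, the part of the constant term with positive exponent gives an exact sequence
$$
0\lgr\Ll\lgr\Aa^P_{\Pi[3]}\lgr\ind_P^{G'}\big(\Pi|\det|\otimes\Aa_\Pi\otimes\C[\log|\det|]\big)\lgr0.
$$
The kernel is identified by Langlands' criterion for square--integrability. Surjectivity follows by taking Laurent coefficients of Eisenstein series. The quotient is a union of successive extensions of $I(1)$, and by Lemma 3.2 $(iii)$ it has no cohomology in degrees $\le b'+1$. This proves the first assertion.

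Let $\sigma'$ be discrete with parameter $\Pi[3]$. By (A2),
\begin{equation}
\sigma'_v\ \text{ is a constituent of }\ \ind_Q^{G'}(\eta_v\circ\nu)
\end{equation}
wherever $\eta_v$ is defined. Hence $\sigma'_\infty=J_\infty$. If $\sigma'_p$ has an ordinary vector, then $\sigma'_p=J(\pi_p)$ by Lemma 3.3. If $v\notin\Sigma$ and $\sigma'_v$ is unramified, it embeds in $J(\pi_v)$. We let $\mathcal C$ be the contribution of the cusp forms, and conclude by Lemma 3.2 $(i)$ and Lemma 3.1.

\section{Restriction to the boundary}

\subsection{} The construction in \cite{Sc}, \cite[\S2]{Cl2} uses the cohomology of degree zero of the fibres of $S^P\to S^M$. We need an intermediate degree. We reach it by passing to a level where it becomes the top degree.

Let $U=N\cap N_Q$ and $\ell=2d\dim U$. The longest element of $W_M$ preserves $N$ and sends $\mu$ to $-\mu$. So $N$ has as many roots negative on $\mu$ as positive, and counting the roots of $N_Q$ gives
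$$
b'=\ell+b_n+b.
$$
The roots common to $B^P$ and $B^Q$ are those of $B_M$, $B_L$ and $U$. Their sum is $(\rho_M+\rho_P)+(\rho_L+\rho_Q)$. By (3.1), the sum of the roots of $U$ is then $2\rho\circ\nu+(n-1)\det$.

The group $C=B_{M,0}U_0$ is contained in $P(F_p)\cap Q_0$. Let $Y=\chi'\otimes X^\circ/p^k$. We first restrict, by
$$
H^i(S^{G'}_{K^pQ_0},Y)\lgr H^i(S^P_{K_P^pC},Y).
$$
The fibres of $S^P\to S^M$ are nilmanifolds. Their cohomology with finite $p$--torsion coefficients is the continuous cohomology of their level subgroup at $p$. In the limit, the Leray spectral sequence has
$$
E_2^{i,j}=H^i\big(S^M_{K_M^pB_{M,0}},H^j(U_0,Y)\big).
$$
The group $U_0$ is a torsion--free nilpotent $p$--adic group of dimension $\ell$, acting trivially on $Y$. So $H^j(U_0,Y)=0$ for $j>\ell$, and $H^\ell(U_0,Y)=\chi_M\otimes X^\circ/p^k$ with
$$
\chi_M=\chi'-2\rho\circ\nu-(n-1)\det=-\lambda\circ\nu-(n-1)\det.
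$$
We apply the edge map to $E_2^{i-\ell,\ell}$, project to the ordinary part for $B_M$, and pass to the limit.

The term $(n-1)\det$ in $\chi_M$ is removed by multiplying by the class of degree zero that the $p$--adic character attached to $|\det|^{1-n}$ defines. We are then in the cohomology of $M=GL(n)\times G$ with the weights of \S2.3, and we project to the eigenspace of $\Pi$ for both factors. This gives maps
$$
r:\HH^{b'+j}_{G'}(X)_{\Pi[3]}\lgr\HH_M^{b_n+b+j}(X\circ\nu)_{\Pi,\Pi}.
$$
They are natural in $X$ and commute, up to sign, with the connecting maps. For $g\in P(\A_f^p)$ with image $\bar g$ in $M$,
\begin{equation}
r(gf)=\delta_P^{1/2}(\bar g)\,|\det\bar g|^{-1}\ \bar g\,r(f).
\end{equation}

\begin{prop}
For $X=\C$ and $u\in\Rr$, viewed as a function on $G'(F_\Sigma)$, we have, up to non--zero scalars,
$$
r(u\otimes1)=u(1)\otimes1,\qquad r(u\otimes\varphi)=u(1)\otimes(\varphi\circ\nu,\varphi).
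$$
In the second formula the two components are those of the K\"unneth decomposition, and $\varphi\circ\nu$ is taken modulo $\log|\det|$.
\end{prop}

We apply Kostant's theorem \cite{Ko} to the Borel subgroups $\bar B_MN$ and $B_L\bar N_Q$, where a bar denotes the opposite group. The roots of the first which are not roots of the second are those of $U$. The highest weight of $V'$ for the second is $\chi'$. Hence $H^\ell(\fn,V')$ has a constituent $V_M$ of lowest weight $\chi_M$, whose lowest vector is represented by the cocycle
$$
\Big(\bigwedge_{\tau,\ \alpha\in U}e_{\tau,\alpha}^*\Big)\otimes v_{\chi'}.
$$
The map $H^\ell(\fn,V')\to H^\ell(\mathfrak u,\chi')=\chi_M$ is $B_M$--equivariant, and is visibly non--zero on this cocycle. It is therefore the projection to $V_M$, followed by the projection to the lowest weight.

Let $\alpha$ be a class represented by forms in $\Ll$. Its restriction to $S^P$ is represented by the constant term \cite{Schw}. It thus comes from the $(\mathfrak p,K_{M,\infty})$--cohomology of $\Pi|\det|^{n-1}\otimes\Aa_\Pi\otimes V'$. In the Hochschild--Serre spectral sequence of this module for $\fn$, only $V_M$ contributes, because of the infinitesimal character. So the restriction of $\alpha$ lies in the step of the Leray filtration with fibre degree $\le\ell$. Its leading term is the class $\beta\in H^\bullet(S^M,V_M)$ obtained by evaluating the constant term at $1$.

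After multiplication by a power of $p$, this remains true with coefficients in a lattice of $V'$. The Leray spectral sequence for this lattice maps to the one at level $C$ with coefficients $\chi'/p^k$. On the fibre cohomology of degree $\ell$ the map is, rationally, the one we have just computed. By (2.1), $r(\alpha)$ is a fixed non--zero multiple of the ordinary projection of $\beta$.

It remains to compute this place by place. At infinity we use Lemma 3.2 $(ii)$. At $p$, the ordinary projection of $\ind_{B_M}^M(\eta_p\circ\nu)$ is given by evaluation at $1$, and $f_p(1)=1$ by Lemma 3.3. At the other places outside $\Sigma$ we evaluate a spherical vector. This proves the proposition.

\subsection{} The Satake parameters of the residual representation satisfy a relation, namely that $\Pi$ is the transfer of $\pi$. We show that it persists in all deformations.

\begin{prop}
Let $v\notin\Sigma$ be prime to $p$, and let $f\in\HH^{b'}_{G'}(X)_{\Pi[3]}$ be unramified at $v$. For every spherical Hecke operator $h$ of $GL(n,F_v)$,
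$$
(h\otimes1)\,r(f)=(1\otimes h^G)\,r(f).
$$
\end{prop}

The argument is local, and we drop the index $v$. Let $Y$ now be the representation of $G'(F_v)$ generated by $f$. It has finite length. By induction on the length of $X$, Proposition 3.4 and (3.3), all its constituents occur in $\ind_Q(\eta\circ\nu)$.

Write $|\eta|=|\ |^e$ with $e\in\R^m$. We have $|e_i|<\frac12$, and we may assume $e$ dominant. The exponents of $Y$ are characters $w\xi$ of $T'$, with real part $w(e\circ\nu)-w\rho_L$. The coordinates of the first term are less than $\frac12$ in absolute value, and those of the second are integers. So $w\xi$ determines both terms. We call $-w\rho_L$ its \textit{integral part}. Let $Y^\natural$ be the direct summand of the Jacquet module $Y_Q$ in which the integral parts vanish on $\mu$. The functor $Y\mapsto Y^\natural$ is exact.

\vskip2mm

(1) \textit{$Y^\natural$ is of the form $E\circ\nu$, for a finite--dimensional unramified representation $E$ of $T(F_v)$.}

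The exponents of $\ind_Q(\eta\circ\nu)$ along $B^Q$ are the $w\xi$ for which $w$ sends the roots of $B_L$ to roots of $B^Q$. The latter are $\ge0$ on $\mu$. If $w\rho_L$ vanishes on $\mu$, then $w$ must permute the roots of $B_L$. In that case $w\xi$ is the product of $\delta_{B_L}^{-1/2}$ and a character of $L$, and an irreducible representation of $L$ with this exponent is that character. Thus $Y^\natural$ is finite--dimensional, and the factors $SL(3)$ and $Sp(2)$ act trivially on it.

\vskip2mm

(2) \textit{Every constituent $\sigma'$ of $\ind_Q(\eta\circ\nu)$ has $\sigma'^\natural\ne0$.}

Let $Q_1=L_1N_1\supset Q$ be the parabolic subgroup defined by $e\circ\nu$. For a root $\alpha$ outside $L_1$ we have $0<|\langle e\circ\nu,\alpha^\vee\rangle|<1$, so the real part of $\xi\circ\alpha^\vee$ is not an integer. Now $\sigma'$ embeds in $\ind_{B'}\xi$ for some Borel subgroup $B'\supset T'$, and by (B) we can take $B'\subset Q_1$. Hence $\sigma'_{Q_1}$ has a constituent with cuspidal support $W_{L_1}\xi$.

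If $w\xi\in W_{L_1}\xi$, then $w$ fixes $e\circ\nu$ and so lies in $W_{L_1}$. The part of $\ind_Q(\eta\circ\nu)_{Q_1}$ with this support is therefore $\ind_{Q\cap L_1}^{L_1}(\eta\circ\nu)$. This is unitary up to a twist. Each of its constituents is then a submodule, and has $\eta\circ\nu$ in its Jacquet module. This proves (2).

\vskip2mm

By Frobenius reciprocity we have a map $Y\to\ind_Q(E\circ\nu)$. Its kernel is annihilated by the functor $\natural$, so by (2) the map is injective.

By (4.1), $r$ factors through the Jacquet module $Y_P$. The exponents of its target are conjugates of $\eta\circ\nu$, so it factors through the summand of $Y_P$ with integral part $-\det=-\rho_L$. The stabiliser of $\det$ in the Weyl group of $G'$ is exactly $W_M$. In the geometric lemma for $\ind_Q(E\circ\nu)_P$, this integral part therefore comes only from the double coset $PQ$, whose contribution is
$$
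\ind_{B_M}^M(E\circ\nu)\otimes|\det|^{-1}.
$$
Hence $r(f)$ is a spherical vector in a subquotient of $\ind_{B_M}^M(E\circ\nu)$. On the spherical vectors of this representation, the Hecke algebra of $M$ acts by its Satake transform followed by $\nu$. The operators $h\otimes1$ and $1\otimes h^G$ have the same image. This proves the proposition.

\section{The transfer}

\subsection{} We separate the two factors of $S^M=S^{GL(n)}\times S^G$ by slant products. Let $z\in\D_n$, at some neat level. When the level of $GL(n)$ at $p$ is reduced to the unipotent radical of its Borel subgroup, the coefficients become constant along $S^{GL(n)}$. The slant product with $z$ then gives maps
$$
\HH_M^{b_n+b+j}(X\circ\nu)\lgr\HH_G^{b+j}(X),\qquad c\longmapsto z\ba c,
$$
defined on the classes of this level. They commute with the Hecke operators of $G$ and, up to sign, with the connecting maps. They are $\Lambda_n$--linear in $z$, through $\Lambda_n\to\Lambda$, and $(hz)\ba c=z\ba(h\otimes1)c$. On the eigenspace of $\Pi$ they are therefore defined for $z\in\hat\D_n$.

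For $X=\C$, the map is the pairing with $z$ on the K\"unneth component of degree $b_n$, and is zero on the others. Every linear form on $\Ff_n^0(\C)$, at the given level, is obtained in this way, since this space is $\mathrm{Hom}(\hat\D_n,\C)$. In the same way $z'\in\hat\D$ defines maps $c\mapsto c/z'$, with values in $\HH_{GL(n)}^{b_n+j}(X\circ\nu)$.

\subsection{} We now prove Theorem 1.1. Put $A=\hat\T_n\otimes_{\hat\Lambda_n}\hat\Lambda$. By Lemma 2.2 it is a quotient of $\hat\Lambda$, and
\begin{equation}
\Ff_\Pi^0(X\circ\nu)=\mathrm{Hom}_{\hat\Lambda}(A,X).
\end{equation}

Choose a level $K'\subset G'(F_\Sigma)$ so small that $J(\sigma)^{K'}\ne0$ for every $\sigma$ having vectors of the given level of $G$. By Proposition 3.4, some Hecke operator at $\Sigma$ is the identity on $\Rr^{K'}$ and zero on $\mathcal C^{K'}$. It cuts out a direct summand $\Ff_{\rm res}$ of $\Ff_{G'}^{K'}$, with
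$$
\Ff_{\rm res}^j(\C)=\Rr^{K'}\otimes\wedge^j\fa^*\qquad(j=0,1).
$$

Consider first the morphisms $\Ff_{\rm res}(X)\to\Ff_\Pi(X\circ\nu)$ obtained by composing $f\mapsto r(gf)/z'$, for $g\in G'(F_\Sigma)$, with the morphisms of \S2.3. For $X=\C$, Proposition 4.1 shows that each is the tensor product of a linear form on $\Rr^{K'}$ and a map at infinity. The linear form is the same in both degrees. These forms span the dual of $\Rr^{K'}$, because a function on $G'(F_\Sigma)$ is determined by its values. The map at infinity is bijective in degree $0$. In degree $1$ it is
$$
\fa^*\lgr\fa_n^*/\C\log|\det|,\qquad\varphi\longmapsto\varphi\circ\nu,
$$
which is injective since $\nu$ is surjective and is trivial on the centre of $GL(n)$. Choose a basis among these linear forms. Lemma 2.1 and (5.1) give
\begin{equation}
\Ff_{\rm res}^0(X)\cong\mathrm{Hom}_{\hat\Lambda}(A,X)^{\dim\Rr^{K'}}.
\end{equation}

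Consider next the morphisms $\Ff_{\rm res}\to\Ff_\sigma$ obtained in the same way from $f\mapsto z\ba r(gf)$. For $X=\C$, such a morphism vanishes on the summands of $\Rr$ other than that of $\sigma$. On that summand it is the product of the identity of $m(\sigma)$, a linear form on $J(\sigma)^{K'}$, and a non--zero scalar on $\wedge^j\fa^*$. Again the linear forms span the dual. Choosing bases, we get from Lemma 2.1
\begin{equation}
\Ff_{\rm res}^0(X)\ \xrightarrow{\ \sim\ }\ \bigoplus_\sigma\Ff_\sigma^0(X)^{\dim J(\sigma)^{K'}}.
\end{equation}

By (5.2) and (5.3), each $\Ff_\sigma^0$ occurring in (2.7) is represented by a direct summand of a free $A$--module. Since $A$ is local, $\hat\D$ is free over $A$. It is non--zero by (2.6).

Let $h\in\Hh_n$. By Lemma 2.2 there is an element $\theta(h)\in\hat\Lambda_n$ by which $h$ acts on $\hat\D_n$ at all levels. For $f\in\Ff^0_{\rm res}(X)$, Proposition 4.2 gives
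$$
h^G\big(z\ba r(gf)\big)=z\ba(h\otimes1)\,r(gf)=(hz)\ba r(gf)=\theta(h)\big(z\ba r(gf)\big).
$$
Since (5.3) is surjective, $h^G$ acts on each of these $\Ff_\sigma^0$, hence on $\hat\D$, by the image of $\theta(h)$ in $A$. The algebra $\hat\T$ is generated over $\hat\Lambda$ by the $h^G$, and acts faithfully on $\hat\D$. Therefore $\hat\T=A$, compatibly with the Hecke operators.

Finally write $A=\hat\Lambda/I$ and $\hat\D=A^k$. By (2.3), $\mathrm{Ext}^1_{\hat\Lambda}(\hat\D,\C)$ embeds in $\Ff^1_G(\C)$ at the given level, which has dimension $kmd$ by (2.6). So $I$ is generated by at most $md$ elements. As $\hat\Lambda$ has dimension $2md$, the last assertion of the theorem follows from Krull's principal ideal theorem.

\vskip2mm

We deduce Corollary 1.2. The image of $\T_n$ in $A=\hat\T$ is generated by the images of $\Lambda$ and $\Hh$, so it is $\T_\pi$. Since $A$ is also the completed local ring of $\T_n\otimes_{\Lambda_n}\Lambda$ at $\Pi$, we obtain $(i)$.

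If $F$ is CM, Scholze \cite[Theorem 5.4.1]{Sc} constructs a determinant with values in the Hecke algebra of each $H^i(S^{GL(n)}_K,\Z/p^k)$, modulo an ideal whose order of nilpotence depends only on $n$ and $[F:\Q]$. The finite set of places that must be excluded does not depend on $k$ or on $K_p$. The action of $\Hh_n$ on $\D_n$ factors through the limit of these algebras. By Chebotarev's theorem the determinants define one with values in the reduced quotient of $\T_n$. Composing with $(i)$, we obtain $(ii)$.

\subsection{} These results cannot in general be obtained by interpolation. Let $F^+$ be the largest totally real subfield of $F$. Suppose that a cuspidal cohomological representation of $GL(n)$ has a weight of the form $\kappa\circ\nu$. Purity, applied to all its conjugates \cite[Th\'eor\`eme 3.13, Lemme 4.9]{Cl1}, shows that $\kappa_\tau$ depends only on the restriction of $\tau$ to $F^+$. The points of $\T_\pi$ whose transfer is classical and cuspidal thus lie in an analytic subspace of dimension at most $m[F^+:\Q]$. If $F$ is not CM, this is smaller than $md$.

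For instance, take $F=\Q(\sqrt{-3},\sqrt[3]{2})$, $p=11$ and $G=SL(2)$, and let $\pi$ come from the base change of Ramanujan's form $\Delta$. Every family through $\pi$ has dimension at least $3$, and has a symmetric square lift. The points where the lift is classical and cuspidal lie on an analytic curve.

The method has clear limits. It starts from the pole of a complex $L$--function. It therefore says nothing about a component with no classical point, nor about an eigensystem modulo $p$ which does not lift. Hypothesis $(b)$ is the condition for $\Pi[3]$ to be cohomological, and excludes the trivial coefficient system. Finally, at a real place the packet of $\Pi[3]$ has several members, with cohomology in different degrees, and the proof of Proposition 3.4 does not apply.

\begin{thebibliography}{99}

\bibitem{ACC} Allen, P.; Calegari, F.; Caraiani, A.; Gee, T.; Helm, D.; Le Hung, B.; Newton, J.; Scholze, P.; Taylor, R.; Thorne, J. Potential automorphy over CM fields. Ann. of Math. 197 (2023), 897--1113.
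\bibitem{Ar} Arthur, J. The endoscopic classification of representations: orthogonal and symplectic groups. Amer. Math. Soc. Colloq. Publ. 61, 2013.
\bibitem{AG} Atobe, H.; Gan, W. T.; Ichino, A.; Kaletha, T.; M\'{\i}nguez, A.; Shin, S. W. Local intertwining relations and co-tempered $A$-packets of classical groups. arXiv:2410.13504.
\bibitem{BZ} Bernstein, I. N.; Zelevinsky, A. V. Induced representations of reductive $p$-adic groups I. Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 441--472.
\bibitem{BW} Borel, A.; Wallach, N. Continuous cohomology, discrete subgroups, and representations of reductive groups. Ann. of Math. Studies 94, 1980.
\bibitem{CM} Calegari, F.; Mazur, B. Nearly ordinary Galois deformations over arbitrary number fields. J. Inst. Math. Jussieu 8 (2009), 99--177.
\bibitem{CN} Caraiani, A.; Newton, J. On the modularity of elliptic curves over imaginary quadratic fields. arXiv:2301.10509.
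\bibitem{Ch} Chenevier, G. Une correspondance de Jacquet--Langlands $p$-adique. Duke Math. J. 126 (2005), 161--194.
\bibitem{Cl1} Clozel, L. Motifs et formes automorphes: applications du principe de fonctorialit\'e. Automorphic forms, Shimura varieties, and $L$-functions I, 77--159, Academic Press, 1990.
\bibitem{Cl2} Clozel, L. On the Eisenstein functoriality in cohomology for maximal parabolic subgroups. arXiv preprint, June 2020.
\bibitem{F} Franke, J. Harmonic analysis in weighted $L_2$-spaces. Ann. Sci. \'Ecole Norm. Sup. 31 (1998), 181--279.
\bibitem{FS} Franke, J.; Schwermer, J. A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups. Math. Ann. 311 (1998), 765--790.
\bibitem{HD} Halleck-Dub\'e, C. The weighted fundamental lemma for non-split groups. arXiv:2611.26750.
\bibitem{Han} Hansen, D. Universal eigenvarieties, trianguline Galois representations, and $p$-adic Langlands functoriality. J. reine angew. Math. 730 (2017), 1--64.
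\bibitem{HT} Hansen, D.; Thorne, J. On the $GL_n$-eigenvariety and a conjecture of Venkatesh. Selecta Math. 23 (2017), 1205--1234.
\bibitem{Ha} Harder, G. Interpolating coefficient systems and $p$-ordinary cohomology of arithmetic groups. Groups Geom. Dyn. 5 (2011), 393--444.
\bibitem{Hi} Hida, H. Control theorems of $p$-nearly ordinary cohomology groups for $SL(n)$. Bull. Soc. Math. France 123 (1995), 425--475.
\bibitem{JS} Jacquet, H.; Shalika, J. On Euler products and the classification of automorphic representations I, II. Amer. J. Math. 103 (1981), 499--558, 777--815.
\bibitem{KT} Khare, C.; Thorne, J. Potential automorphy and the Leopoldt conjecture. Amer. J. Math. 139 (2017), 1205--1273.
\bibitem{Ko} Kostant, B. Lie algebra cohomology and the generalized Borel--Weil theorem. Ann. of Math. 74 (1961), 329--387.
\bibitem{LRS} Luo, W.; Rudnick, Z.; Sarnak, P. On the generalized Ramanujan conjecture for $GL(n)$. Proc. Sympos. Pure Math. 66, Part 2, 301--310, 1999.
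\bibitem{Mo} M{\oe}glin, C. Formes automorphes de carr\'e int\'egrable non cuspidales. Manuscripta Math. 127 (2008), 411--467.
\bibitem{MW} M{\oe}glin, C.; Waldspurger, J.-L. D\'ecomposition spectrale et s\'eries d'Eisenstein. Progress in Math. 113, Birkh\"auser, 1994.
\bibitem{PV} Prasanna, K.; Venkatesh, A. Automorphic cohomology, motivic cohomology, and the adjoint $L$-function. Ast\'erisque 428 (2021).
\bibitem{RS} Rohlfs, J.; Speh, B. Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes. On certain $L$-functions, Clay Math. Proc. 13, 2011.
\bibitem{Sc} Scholze, P. On torsion in the cohomology of locally symmetric varieties. Ann. of Math. 182 (2015), 945--1066.
\bibitem{Schw} Schwermer, J. Kohomologie arithmetisch definierter Gruppen und Eisensteinreihen. Lecture Notes in Math. 988, Springer, 1983.
\bibitem{TU} Tilouine, J.; Urban, E. Several-variable $p$-adic families of Siegel--Hilbert cusp eigensystems and their Galois representations. Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 499--574.

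\end{thebibliography}
\end{document}
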